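\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\H}{\operatorname{H}}
\newcommand{\I}{\operatorname{I}}
\newcommand{\IH}{\operatorname{IH}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\uCH}{\underline{\mathrm{CH}}}
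\newcommand{\uIH}{\underline{\mathrm{IH}}}
\newcommand{\uJ}{\underline{\mathrm{J}}}
\newcommand{\uK}{\underline{\mathrm{K}}}
\newcommand{\udeg}{\operatorname{\underline{\smash{deg}}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\crk}{\operatorname{crk}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Singular Hodge theory by deletion and contraction]{Singular Hodge theory for matroids\\ by deletion and contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof of the K\"ahler package for the intersection cohomology module of a matroid, a theorem of Braden, Huh, Matherne, Proudfoot, and Wang. The module is built from filtered quadratic spaces indexed by flats, and three explicit identities carry positivity from smaller matroids to larger ones. No earlier hard Lefschetz theorem or Hodge--Riemann relation is assumed.
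\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Results}
Let $\M$ be a loopless matroid of rank $d$ on a finite set $E$, with lattice of flats $\cL(\M)$. For a flat $F$, put $\crk F=d-\rk F$. The {\bf localization} $\M^F$ and the {\bf contraction} $\M_F$ are the matroids on $F$ and $E\setminus F$ whose lattices of flats are the intervals below and above $F$. The {\bf deletion} of an element $i$ is denoted $\M\setminus i$. All vector spaces are over $\Q$.

The {\bf Kazhdan--Lusztig polynomial} $P_\M(t)$ of \cite{EPW} and the {\bf \boldmath$Z$-polynomial} $Z_\M(t)$ of \cite{PXY} are determined by the following conditions \cite[Theorem 2.2]{BV}: we have $P_\M=1$ if $d=0$, we have $\deg P_\M<d/2$ if $d>0$, and
\begin{equation}\label{eq:Z}
Z_\M(t)=\sum_{F\in\cL(\M)}t^{\rk F}P_{\M_F}(t)=t^dZ_\M(t^{-1}).
\end{equation}
If a finite group acts on $\M$, the same conditions determine the equivariant polynomials of \cite{GPY,PXY}. Their coefficients are virtual representations, and the contribution of an orbit of flats to \eqref{eq:Z} is induced from a stabilizer; see \cite[Corollary 4.5]{Pro}.

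\begin{theorem}[{\cite[Theorems 1.1--1.4]{SHT}}]\label{thm:applications}
Every matroid $\M$ has the following properties.
\begin{enumerate}
\item If $k\le j\le d-k$, the flats of rank $k$ can be matched with distinct flats of rank $j$ containing them. The permutation representation of $\operatorname{Aut}(\M)$ on flats of rank $k$ embeds in the one on flats of rank $j$.
\item The polynomials $P_\M$ and $P_\M-P_{\M_F}$ have nonnegative coefficients, and $Z_\M$ is unimodal. The same holds equivariantly, for groups fixing $F$ in the case of $P_\M-P_{\M_F}$.
\end{enumerate}
\end{theorem}

Part (1) contains the Top-Heavy conjecture of Dowling and Wilson \cite{DW}. Behind both parts is a theorem about a module over the {\bf graded M\"obius algebra} $\H(\M)$. This algebra has a basis element $y_F$ of degree $\rk F$ for each flat $F$. The product $y_Fy_G$ is $y_{F\vee G}$ if $\rk(F\vee G)=\rk F+\rk G$, and is zero otherwise. We write $y_i$ for the basis element indexed by the closure of $i\in E$, and $\mm$ for the ideal generated by the $y_i$.

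The algebra $\H(\M)$ is a subalgebra of the {\bf augmented Chow ring} $\CH(\M)$, which has a degree map $\deg\colon\CH^d(\M)\to\Q$; see Section \ref{sec:rings}. Decompose $\CH(\M)$ in any way into indecomposable graded $\H(\M)$-modules. The summand containing $1$ is the {\bf intersection cohomology module} $\IH(\M)$. Our purpose is to give a short proof of the following theorem.

\begin{theorem}[{\cite[Theorem 1.6]{SHT}}]\label{thm:main}
Let $\ell=\sum_{i\in E}c_iy_i$ with all $c_i>0$, and let $0\le k\le d/2$.
\begin{enumerate}
\item (Poincar\'e duality) The pairing $\deg(\eta\xi)$ between $\IH^k(\M)$ and $\IH^{d-k}(\M)$ is perfect.
\item (Hard Lefschetz) The map $\ell^{d-2k}\colon\IH^k(\M)\to\IH^{d-k}(\M)$ is bijective.
\item (Hodge--Riemann) If $0\ne\eta\in\IH^k(\M)$ and $\ell^{d-2k+1}\eta=0$, then $(-1)^k\deg(\ell^{d-2k}\eta^2)>0$.
\end{enumerate}
\end{theorem}

In \cite{SHT}, this is proved as part of a theorem with fifteen statements, which also concerns a canonical choice of $\IH(\M)$ and two auxiliary modules. We do not need those statements for Theorem \ref{thm:main}, but we deduce all fifteen afterwards, in Theorem \ref{thm:all}.

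\subsection{Proof strategy}
We attach a quadratic space $V_F$ to each flat and filter the orthogonal sum of these spaces. The associated graded space will be $\IH(\M)$. The spaces are constructed from the top of the lattice downwards. Once they are known above $F$, the space $V_F$ is forced: it is a subquotient of $\bigoplus_{G>F}V_G$ with the sign of the form reversed. This step succeeds provided that certain forms are definite.

Definiteness is proved by deleting an element $i$. Merging the spaces at $F$ and $F\cup i$ gives an object of the same kind on $\M\setminus i$, which is understood by induction. We then use three identities, numbered \eqref{eq:first}, \eqref{eq:second}, and \eqref{eq:third} below. Each expresses a form of unknown sign as a sum of terms that already have the desired sign. The first constructs $V_\varnothing$, the second controls the merged object in the middle degree, and the third gives the Hodge--Riemann relations for $\ell$. Poincar\'e duality holds by construction, and hard Lefschetz follows from the other two statements.

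\subsection{The realizable case}
The following picture motivates the definitions and is not used in any proof. A complex realization of $\M$ gives a projective variety $Y\subseteq(\mathbb{P}^1)^E$, whose intersection cohomology was used in \cite{HW} to prove the Top-Heavy conjecture for $\M$. The group $\mathbb{C}^\times$ acts on $Y$ with one fixed point for each flat. Setting the equivariant parameter equal to $1$ turns equivariant intersection cohomology into a filtered vector space, and localization splits it into orthogonal pieces $V_F$. Near each fixed point, a normal slice to the stratum is a cone over a projective variety. Our definiteness condition models the Hodge--Riemann relations for that variety.

\subsection{Earlier work}
The proof in \cite{SHT} starts from the K\"ahler package and the semi-small decompositions of Chow rings \cite{AHK,SS}. It obtains a weak Lefschetz statement from Rouquier complexes, proves hard Lefschetz theorems next, and reaches the Hodge--Riemann relations by deformations and signature counts. The shortest previous route that we know is that of Amini, Huh, and Larson \cite{AHL}. They prove a decomposition theorem for arbitrary Lefschetz modules, together with relative hard Lefschetz and relative Hodge--Riemann theorems for a perverse filtration. To reach $\IH(\M)$, one applies it to the K\"ahler package of $\CH(\M)$. Their theorem is much more general than anything proved here, but for matroids our argument replaces both that theorem and its input. Chow rings enter only when we identify our module with $\IH(\M)$, and there Poincar\'e duality suffices. Our proof of Theorem \ref{thm:applications} does not use them at all.

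Several ingredients are borrowed. Building intersection cohomology as a flabby sheaf on a poset goes back to \cite{BBFK,BL,BM}. An equivariant sheaf for matroids is described in \cite[Section 7]{BP}, and our sheaves are a filtered version of it, equipped with forms. Non-equivariant counterparts of our formal results, namely decomposition into standard pieces, stability under deletion, and the embedding into $\CH(\M)$, appear in \cite{Parity}. Induction by deletion comes from \cite{BV,SS,SHT}. The principle that definite local forms control decompositions is due to de Cataldo and Migliorini \cite{dCM}; see also \cite{EW}, and see \cite{Wil} for Hodge--Riemann relations on equivariant stalks. What we add is the use of the forms to construct the sheaf, and the direct proofs of their definiteness. For example, Proposition \ref{prop:first} corresponds to the comparison of two Lefschetz operators in \cite[Section 11.2]{SHT}, but it does not require hard Lefschetz to be known beforehand. This is what removes the Rouquier complexes.

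Coron \cite{Cor} has proved the nonnegativity of $P_\M$ by operadic methods. We do not reprove the nonnegativity of inverse Kazhdan--Lusztig polynomials, which is a separate application of Rouquier complexes in \cite{SHT}.

\subsection{Outline}
Section \ref{sec:sheaves} sets up the linear algebra. Section \ref{sec:local} constructs the spaces $V_F$. Section \ref{sec:global} proves the K\"ahler package for the resulting module and deduces Theorem \ref{thm:applications}. Section \ref{sec:proof} identifies the module with $\IH(\M)$, which completes the proof of Theorem \ref{thm:main}. Section \ref{sec:canonical} is a supplement on the canonical decomposition.

\section{Sheaves on the lattice of flats}\label{sec:sheaves}

A {\bf quadratic space} is a finite-dimensional vector space with a nondegenerate symmetric bilinear form $\langle-,-\rangle$. If $S$ is a subspace of an orthogonal sum $X\oplus Y$ of quadratic spaces, then
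\begin{equation}\label{eq:perp}
S^\perp\cap X\ \text{ is the orthogonal complement in $X$ of the projection of $S$ to $X$.}
\end{equation}
Filtrations are increasing, indexed by $\Z$, zero in low degrees, and exhaustive.

\subsection{Definition of a sheaf}
Suppose that quadratic spaces $V_F$ are given for the flats in an upper set $U\subseteq\cL(\M)$. For $U'\subseteq U$, let $V(U')$ be the orthogonal sum of the $V_F$ with $F\in U'$. We use the abbreviations $V(\ge F)$ and $V(>F)$. We view $V(U')$ as a subspace of $V(U)$ and call the projection onto it {\bf restriction}. The component of $v$ in $V_F$ is written $v_F$.

Suppose also that each $V(\ge F)$ has a filtration $N_k(F)$. For an upper set $U'\subseteq U$, put
\[
\Gamma_k(U')=\{v\in V(U')\mid v|_{\ge G}\in N_k(G)\text{ for all }G\in U'\}.
\]
Whenever all flats strictly above $F$ lie in $U$, define subspaces of $V(>F)$ by
\[
L_k(F)=\Gamma_k(>F)\qquad\text{and}\qquad C_k(F)=L_{\crk F-1-k}(F)^\perp.
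\]

\begin{definition}
These data form a {\bf sheaf} on $U$ if, for all $F\in U$ and all $k$,
\begin{enumerate}
\item[(S1)] the orthogonal complement of $N_k(F)$ in $V(\ge F)$ is $N_{\crk F-1-k}(F)$, and
\item[(S2)] the restriction of $N_k(F)$ to $V(>F)$ is equal to $L_k(F)$.
\end{enumerate}
The {\bf stalk} $V_F$ is filtered by the projections $V_{F,k}$ of the spaces $N_k(F)$. An isomorphism of sheaves is a family of isometries of stalks that identifies the filtrations $N_k(F)$.
\end{definition}

Note that $\Gamma_k(\ge F)=N_k(F)$, and that the part of a sheaf on the flats $\ge F$ is a sheaf on $\cL(\M_F)$.

\begin{lemma}\label{lem:basic}
Consider a sheaf on $U$, and a flat $F$ such that every $G>F$ lies in $U$.
\begin{enumerate}
\item For upper sets $U''\subseteq U'\subseteq U$, the restriction $\Gamma_k(U')\to\Gamma_k(U'')$ is surjective.
\item We have $C_k(F)=\sum_{G>F}N_{k-\rk G+\rk F}(G)$.
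\item If $F\in U$, then $N_k(F)\cap V(>F)=C_k(F)$ and $N_k(F)\cap V_F=(V_{F,\crk F-1-k})^\perp$.
\item We have $C_k(F)\subseteq L_k(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend over one flat at a time, in decreasing order of rank, using (S2). By (S1), a vector lies in $L_{\crk F-1-k}(F)$ exactly when it is orthogonal to each summand in (2), which proves (2). Part (3) follows from \eqref{eq:perp} and the two axioms.

For (4), let $G,H>F$ and $v\in N_j(G)$, where $j=k-\rk G+\rk F$. Then $v|_{\ge H}=v|_{\ge G\vee H}$ lies in $N_j(G\vee H)$. By (2) and (3) at $H$, it lies in $N_{j+\rk(G\vee H)-\rk H}(H)$. This index is at most $k$ by submodularity of the rank function.
\end{proof}

\subsection{Polarized sheaves}
In this subsection we write $c=\crk F$ and $m=\lfloor(c-1)/2\rfloor$, so that $k\le m$ means $2k<c$. A vector in $V_{F,k}\cap(V_{F,k-1})^\perp$ is called {\bf primitive of degree \boldmath$k$}.

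\begin{definition}
A sheaf is {\bf polarized at \boldmath$F$} if
\begin{enumerate}
\item[(P1)] $N_k(F)\cap V_F=0$ whenever $2k<c$, and
\item[(P2)] $(-1)^{c+k}\langle a,a\rangle>0$ for all $k$ and all nonzero primitive $a\in V_F$ of degree $k$.
\end{enumerate}
It is {\bf polarized} if this holds at every flat of its domain. The {\bf multiplicity space} at $F$ is $T_F=(V_{F,m})^\perp\subseteq V_F$.
\end{definition}

By induction on $k$, condition (P2) makes every $V_{F,k}$ nondegenerate. By Lemma \ref{lem:basic}(3), condition (P1) says that $V_{F,k}=V_F$ for $2k\ge c-1$. Thus, in a polarized sheaf, $T_F$ is zero if $c$ is odd and is definite of sign $(-1)^{c/2}$ if $c$ is even. For any sheaf, the same lemma gives
\begin{equation}\label{eq:strict}
T_F=0\iff V_{F,m}=V_F\iff N_k(F)\cap V_F=0\text{ whenever }2k\le c.
\end{equation}

The next condition involves only the flats strictly above $F$. We drop $F$ from the notation $L_k(F)$ and $C_k(F)$. For $k\le m$, Lemma \ref{lem:basic}(4) and the definition of $C_k$ give
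\begin{equation}\label{eq:radical}
C_k\subseteq L_k\cap L_k^\perp.
\end{equation}

\begin{definition}
A sheaf has {\bf definite boundary at \boldmath$F$} if, for all $k\le m$,
\[
(-1)^{c+k-1}\langle v,v\rangle>0\quad\text{for every $v\in L_k\cap L_{k-1}^\perp$ that is not in $C_k$.}
\]
\end{definition}

\begin{lemma}\label{lem:boundary}
Let $F$ be a proper flat.
\begin{enumerate}
\item A sheaf satisfying (P1) at $F$ has definite boundary at $F$ if and only if (P2) holds at $F$ for all $k\le m$.
\item A sheaf on the flats $>F$ with definite boundary at $F$ extends to a sheaf on the flats $\ge F$ that is polarized at $F$ and has $T_F=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (P1) and (S2), there is a linear map $\pi\colon L_m\to V_F$ such that
\begin{equation}\label{eq:graph}
N_k(F)=\{(\pi v,v)\mid v\in L_k\}\quad\text{for all }k\le m.
\end{equation}
Since $N_m(F)$ is isotropic by (S1), we have $\langle\pi v,\pi w\rangle=-\langle v,w\rangle$. The map $\pi$ sends $L_k$ onto $V_{F,k}$, with kernel $C_k$ by Lemma \ref{lem:basic}(3). It therefore translates one condition into the other.

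(2) The hypothesis forces equality in \eqref{eq:radical}. Let $V_F=L_m/C_m$, with the negative of the induced form, and let $\pi$ be the quotient map. Define $N_k(F)$ by \eqref{eq:graph} for $k\le m$ and by (S1) for $k>m$. The space $N_m(F)$ is isotropic. If $c$ is odd, then $C_m=L_m^\perp$, so $\dim V(\ge F)=2\dim L_m$ and $N_m(F)$ is its own orthogonal complement. For either parity, we obtain a filtration satisfying (S1).

Axiom (S2) is clear for $k\le m$. For such $k$ we also have $C_k\subseteq L_k\cap C_m\subseteq L_k\cap L_k^\perp=C_k$, so $N_k(F)\cap V(>F)=C_k$. By \eqref{eq:perp}, the restriction of $N_{c-1-k}(F)$ is $C_k^\perp=L_{c-1-k}$. This gives (S2) in the remaining degrees. Finally, $V_{F,m}=V_F$, so (P1) holds and $T_F=0$ by \eqref{eq:strict}, and (P2) follows from (1).
\end{proof}

\begin{lemma}\label{lem:unique}
Given two polarized sheaves on $U$, any family of isometries between their multiplicity spaces extends uniquely to an isomorphism of sheaves.
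\end{lemma}

\begin{proof}
Suppose that the isomorphism has been defined strictly above $F$. We have $V_F=V_{F,m}\oplus T_F$ orthogonally, and the map $\pi$ in \eqref{eq:graph} identifies $V_{F,m}$ with $L_m/C_m$, with the form negated. Hence exactly one isometry of stalks at $F$ extends the given one on $T_F$ and respects $N_k(F)$ for $k\le m$. By (S1), it respects $N_k(F)$ for all $k$.
\end{proof}

\subsection{The sheaf $\IC(\M)$}
A polarized sheaf on a nonempty upper set is {\bf minimal} if $V_E=\Q$ with $\langle1,1\rangle=1$, and $T_F=0$ for $F\ne E$. Since $T_E=V_E$, Lemma \ref{lem:unique} shows that a minimal sheaf on a given upper set is unique, up to a unique isomorphism that is the identity on $V_E$. We write $\IC(\M)$ for the minimal sheaf on $\cL(\M)$. Its existence will be proved in Section \ref{sec:local}.

\begin{example}\label{ex:boolean}
Let $\M$ be Boolean. Take $V_F=\Q$ with $\langle1,1\rangle=(-1)^{\crk F}$, so that $V(\ge F)$ is the space of functions on the vertices of a cube of dimension $c=\crk F$. Let $N_k(F)$ consist of the polynomial functions of degree at most $k$. The alternating sum over the cube kills polynomials of degree less than $c$, and (S1) follows by counting dimensions.

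For $j\notin F$, let $z_j$ be the indicator function of the flats not containing $j$. The monomials $\prod_{j\in S}z_j$ with $S\subsetneq E\setminus F$ form a basis of $V(>F)$. Restriction to the flats $\ge F\cup j$ kills those involving $z_j$ and preserves the others, and each monomial survives for some $j$. Thus $L_k(F)$ is spanned by the monomials with $|S|\le k$, which gives (S2). Since $V_{F,-1}=0$ and $V_{F,0}=V_F$, this sheaf is $\IC(\M)$.
\end{example}

Suppose that $G$ has even corank $2s$ and that $\IC(\M^G)$ exists. Extend this sheaf by zero to $\cL(\M)$, replace each $N_k(F)$ by $N_{k-s}(F)$, and multiply all forms by a rational number $\lambda$ with $(-1)^s\lambda>0$. Coranks have increased by $2s$, so the result is a polarized sheaf on $\cL(\M)$. We call it a {\bf standard sheaf} with support $G$. Its only nonzero multiplicity space is $T_G=\Q$, with $\langle1,1\rangle=\lambda$.

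\begin{corollary}\label{cor:decomposition}
Suppose that $\IC(\M^G)$ exists for every flat $G$. Then every polarized sheaf on an upper set $U$ is isomorphic to the restriction to $U$ of an orthogonal sum of standard sheaves.
\end{corollary}

\begin{proof}
Diagonalize the forms on the multiplicity spaces and apply Lemma \ref{lem:unique}.
\end{proof}

\section{Deletion induction for the sheaf}\label{sec:local}

\subsection{The pushforward}
Let $i\in E$ be an element that is not a coloop, so that $\M\setminus i$ has rank $d$. Consider the surjection
\[
\delta\colon\cL(\M)\longrightarrow\cL(\M\setminus i),\qquad F\longmapsto F\setminus i.
\]
For a flat $G$ of $\M\setminus i$, its closure $\bar G$ in $\M$ has the same rank, and $\delta(F)\ge G$ if and only if $F\ge\bar G$. Given an upper set $U'\subseteq\cL(\M\setminus i)$ and a sheaf $\cN$ defined on $\delta^{-1}(U')$, define its {\bf pushforward} $\delta_*\cN$ on $U'$ by
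\[
V'_G=\bigoplus_{\delta(F)=G}V_F\qquad\text{and}\qquad N'_k(G)=N_k(\bar G).
\]
Axiom (S1) is unchanged. Every flat $F$ contains the closure of $\delta(F)$, so $\Gamma'_k(U'')=\Gamma_k(\delta^{-1}U'')$ for each upper set $U''\subseteq U'$. Hence (S2) follows from Lemma \ref{lem:basic}(1), and $\delta_*\cN$ is a sheaf.

\subsection{Two positivity statements}
In this subsection, assume also that $\{i\}$ is a flat, which we denote by $i$. It is a proper flat because $i$ is not a coloop, and $\delta^{-1}(\varnothing)=\{\varnothing,i\}$.

\begin{proposition}\label{prop:first}
Let $\cN$ be a polarized sheaf on the nonempty flats of $\M$. If its pushforward to the nonempty flats of $\M\setminus i$ has definite boundary at $\varnothing$, then so does $\cN$.
\end{proposition}

\begin{proof}
Write $L_k,C_k$ and $L'_k,C'_k$ for the spaces attached to $\varnothing$ by the two sheaves. Write vectors of $V(>\varnothing)$ as $v=(v_i,v')$. The map $v\mapsto v'$ sends $L_j$ onto $L'_j$ for every $j$, by Lemma \ref{lem:basic}(1). In particular, $C'_k\subseteq C_k$.

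Let $2k<d$, and let $v\in L_k\cap L_{k-1}^\perp$ lie outside $C_k$. By \eqref{eq:radical}, adding an element of $N_{k-1}(i)\subseteq C_k$ to $v$ changes neither these conditions nor $\langle v,v\rangle$. Since $V_{i,k-1}$ is nondegenerate, we may therefore assume that $v_i$ is primitive of degree $k$. For $w\in L_{k-1}$ we then have $\langle v',w'\rangle=\langle v,w\rangle-\langle v_i,w_i\rangle=0$, so $v'\in L'_k\cap(L'_{k-1})^\perp$. Now multiply the identity
\begin{equation}\label{eq:first}
\langle v,v\rangle=\langle v_i,v_i\rangle+\langle v',v'\rangle
\end{equation}
by $(-1)^{d+k-1}$. The first term on the right becomes nonnegative by (P2) at the flat $i$, which has corank $d-1$. The second becomes nonnegative by hypothesis. If both vanished, we would have $v_i=0$ and $v'\in C'_k$, contrary to $v\notin C_k$.
\end{proof}

\begin{proposition}\label{prop:second}
If $\IC(\M)$ exists and $\delta_*\IC(\M)$ has definite boundary at $\varnothing$, then $\delta_*\IC(\M)$ is polarized at $\varnothing$.
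\end{proposition}

\begin{proof}
The stalk is $W=V_\varnothing\oplus V_i$, filtered by the projections $W_k$ of $N_k(\varnothing)$. If $2k<d$ and $v\in N_k(\varnothing)\cap W$, then $v_i\in N_k(i)\cap V_i=0$ by \eqref{eq:strict}, and so $v\in N_k(\varnothing)\cap V_\varnothing=0$. This proves (P1). Lemma \ref{lem:boundary}(1) gives (P2) for $2k<d$, and (P1) makes it vacuous for $2k>d$.

Suppose that $d=2k$, and let $t\in W$ be nonzero and orthogonal to $W_{k-1}$. By \eqref{eq:strict}, we have $V_{\varnothing,k-1}=V_\varnothing$ and $V_{i,k-1}=V_i$. The first equality gives $W=W_{k-1}+V_i$. Moreover, $V_{i,k-2}\subseteq W_{k-1}$, because $N_{k-2}(i)\subseteq N_{k-1}(\varnothing)$. We can therefore write $t=w+b$, where $w\in W_{k-1}$ and $b\in V_i$ is primitive of degree $k-1$.

Since $W_{k-2}\subseteq V_\varnothing\oplus V_{i,k-2}$, both $t$ and $b$ are orthogonal to $W_{k-2}$. Thus $w$ is primitive of degree $k-1$ in $W$. As $\langle t,w\rangle=0$, we have
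\begin{equation}\label{eq:second}
(-1)^k\langle t,t\rangle=(-1)^k\langle b,b\rangle+(-1)^{k-1}\langle w,w\rangle.
\end{equation}
By (P2) in degree $k-1$ for $V_i$ and for $W$, both terms on the right are nonnegative. At least one is positive, since $t\ne0$.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{thm:existence}
The sheaf $\IC(\M)$ exists for every $\M$, and $\delta_*\IC(\M)$ is polarized for every element $i$ that is not a coloop.
\end{theorem}

\begin{proof}
We use induction on $|E|$. If every element is a coloop, use Example \ref{ex:boolean}. Otherwise, let $i$ be any element that is not a coloop. By uniqueness, it is enough to construct a minimal sheaf whose pushforward is polarized for this $i$. If $\{i\}$ is not a flat, then $i$ has a parallel element, $\delta$ is an isomorphism of ranked lattices, and we are done. So assume that $\{i\}$ is a flat.

The sheaves $\IC(\M_F)$ with $F\ne\varnothing$ exist by induction. By uniqueness, they glue to a minimal sheaf $\cN$ on the nonempty flats of $\M$. We claim that $\delta_*\cN$ is polarized at each nonempty flat $G$ of $\M\setminus i$. If $i\in\bar G$, then $\delta$ identifies the intervals above $\bar G$ and $G$, and the claim is clear. If not, then $\bar G=G$, the element $i$ is not a coloop of $\M_G$, and the claim follows from the inductive hypothesis for $\M_G$.

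By induction, Corollary \ref{cor:decomposition} applies to $\M\setminus i$. It shows that $\delta_*\cN$ extends to a polarized sheaf on all of $\cL(\M\setminus i)$, so $\delta_*\cN$ has definite boundary at $\varnothing$ by Lemma \ref{lem:boundary}(1). By Proposition \ref{prop:first}, so does $\cN$. Lemma \ref{lem:boundary}(2) now extends $\cN$ to $\IC(\M)$, and Proposition \ref{prop:second} shows that its pushforward is polarized at the one remaining flat.
\end{proof}

\begin{example}
Let $\M$ be uniform of rank $2$ on $n\ge3$ elements. The stalks at nonempty flats are copies of $\Q$, with form $1$ at $E$ and $-1$ at each point. The space $L_0(\varnothing)$ is spanned by the constant function, whose square is $1-n$. Thus $V_\varnothing=\Q$ with form $n-1$. In $W=V_\varnothing\oplus V_i$, the line $W_0$ is spanned by $(1,1)$, with square $n-2>0$. Its orthogonal complement is spanned by $(1,n-1)$, with square $-(n-1)(n-2)<0$.
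\end{example}

\section{Deletion induction for the module}\label{sec:global}

\subsection{The graded module of a sheaf}
For a sheaf $\cN$ on $\cL(\M)$, put
\[
\gr\cN=\bigoplus_kN_k(\varnothing)/N_{k-1}(\varnothing),\qquad\text{and let}\qquad\I(\M)=\gr\IC(\M).
\]
By (S1), the form induces a perfect pairing between degrees $k$ and $d-k$. Let $e_F$ be the projection onto $V(\ge F)$. Lemma \ref{lem:basic} gives
\[
e_FN_k(\varnothing)=N_k(F)\subseteq N_{k+\rk F}(\varnothing),
\]
so $e_F$ induces a self-adjoint operator $y_F$ of degree $\rk F$ on $\gr\cN$. Since $e_Fe_G=e_{F\vee G}$, these operators make $\gr\cN$ a graded $\H(\M)$-module.

Restriction gives a surjection $\rho_F\colon\I(\M)\to\I(\M_F)$ of degree zero. It commutes with $y_j$ for $j\notin F$, and it kills the image of $y_j$ for $j\in F$. We have $\langle\eta,y_F\xi\rangle=\langle\rho_F\eta,\rho_F\xi\rangle$, and hence
\begin{equation}\label{eq:contraction}
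\I(\M)/\ker y_F\cong\I(\M_F).
\end{equation}

For $k\le0$, conditions (P1) and (S2) show that an element of $N_k(E)$ extends uniquely over each successive flat in $\IC(\M)$. Thus $N_k(F)=0$ for $k<0$, and $\I^0(\M)=N_0(\varnothing)$ is spanned by a vector $\mathbf1$ with $\mathbf1_E=1$. It satisfies $\langle\mathbf1,y_E\mathbf1\rangle=1$.

\begin{lemma}\label{lem:rigid}
If $d>0$, then $\I(\M)/\mm\I(\M)$ vanishes in degrees $\ge d/2$, and the socle of $\I(\M)$ vanishes in degrees $\le d/2$. For every $d$, each degree-preserving endomorphism of the module $\I(\M)$ is a scalar.
\end{lemma}

\begin{proof}
If $2k\ge d>0$, then $V_{\varnothing,k-1}=V_\varnothing$ by \eqref{eq:strict}. By Lemma \ref{lem:basic}, it follows that
\[
N_k(\varnothing)=N_{k-1}(\varnothing)+C_k(\varnothing)=N_{k-1}(\varnothing)+\sum_{G\ne\varnothing}e_GN_{k-\rk G}(\varnothing).
\]
This is the first assertion. The second follows because the socle is $(\mm\I(\M))^\perp$.

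For the third, we show by induction on $d$ that an endomorphism $f$ with $f(\mathbf1)=0$ is zero. This is clear for $d=0$. For $d>0$, induction and \eqref{eq:contraction} give $y_jf=0$ for all $j$. So $f$ factors through a map from $\I(\M)/\mm\I(\M)$ to the socle, and these have no degree in common.
\end{proof}

\subsection{Adding an operator of square zero}
Let $I$ be a graded quadratic space in which $I^k$ pairs only with $I^{d-k}$, and let $\ell$ be a self-adjoint operator of degree one. We say that $(I,\ell)$ has the {\bf K\"ahler package of degree \boldmath$d$} if
\[
(-1)^k\langle\eta,\ell^{d-2k}\eta\rangle>0\quad\text{whenever }2k\le d,\ \ 0\ne\eta\in I^k,\ \text{ and }\ \ell^{d-2k+1}\eta=0.
\]
This implies that $\ell^{d-2k}\colon I^k\to I^{d-k}$ is injective, hence bijective. It therefore includes all three properties in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:squarezero}
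Let $y$ be a self-adjoint operator of degree one on $I$ that commutes with $\ell$ and satisfies $y^2=0$. Give $\bar I=I/\ker y$ the form $\langle\eta,y\xi\rangle$, and suppose that $(\bar I,\ell)$ has the K\"ahler package of degree $d-1$. Suppose also that either
\begin{enumerate}
\item[(a)] $(I,\ell)$ has the K\"ahler package of degree $d$, or
\item[(b)] $I=I'\oplus yI'$ for an isotropic, $\ell$-stable graded subspace $I'$ on which $y$ is injective.
\end{enumerate}
Then $(I,\ell+y)$ has the K\"ahler package of degree $d$.
\end{lemma}

\begin{proof}
Let $r=d-2k\ge0$, and suppose that $\eta\in I^k$ satisfies
\[
0=(\ell+y)^{r+1}\eta=\ell^{r+1}\eta+(r+1)y\ell^r\eta.
\]
Multiplying by $y$ gives $y\ell^{r+1}\eta=0$. By hard Lefschetz for $\bar I$, there is $q\in I^{k-1}$ with $y\ell^{r+1}q=y\ell^r\eta$. Put $p=\eta-\ell q$ and $\xi=\eta+(r+1)yq$. Then
\[
\ell^{r+1}\xi=0,\qquad y\ell^rp=0,\qquad y\ell^{r+2}q=0.
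\]
Expanding, and reading terms with coefficient $r$ as zero when $r=0$, we find
\begin{align*}
\langle\eta,(\ell+y)^r\eta\rangle&=\langle\eta,\ell^r\eta\rangle+r\langle p,y\ell^{r-1}p\rangle+r\langle q,y\ell^{r+1}q\rangle,\\
\langle\xi,\ell^r\xi\rangle&=\langle\eta,\ell^r\eta\rangle+2(r+1)\langle q,y\ell^{r+1}q\rangle.
\end{align*}
Therefore
\begin{equation}\label{eq:third}
\langle\eta,(\ell+y)^r\eta\rangle=\langle\xi,\ell^r\xi\rangle+r\langle p,y\ell^{r-1}p\rangle-(r+2)\langle q,y\ell^{r+1}q\rangle.
\end{equation}
Multiply by $(-1)^k$. The last two terms become nonnegative by the hypothesis on $\bar I$. In case (a), so does the first. In case (b), write $\xi=a+yb$ with $a,b\in I'$. Then $\ell^{r+1}b=0$, so $b=0$ by hard Lefschetz for $I'\cong\bar I$. Hence $\xi\in I'$ and the first term is zero.

Suppose that all three terms vanish. Then $yq=0$, and also $yp=0$, where for $r=0$ we use $y\ell^rp=0$. Thus $\eta=\xi$ and $y\eta=0$. In case (a), the vanishing of the first term gives $\eta=0$. In case (b), we have $\eta\in I'\cap\ker y=0$.
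\end{proof}

\subsection{The Hodge--Riemann relations}

\begin{theorem}\label{thm:kahler}
If $\ell=\sum_{j\in E}c_jy_j$ with all $c_j>0$, then $(\I(\M),\ell)$ has the K\"ahler package of degree $d$.
\end{theorem}

\begin{proof}
We use induction on $|E|$, the empty case being clear. Choose $i\in E$, not a coloop if possible, and write $\ell=\ell'+c_iy_i$. We apply Lemma \ref{lem:squarezero} to $\ell'$ and $c_iy_i$. Its hypothesis on $\bar I$ holds by \eqref{eq:contraction} and induction.

If $\M$ is Boolean, Example \ref{ex:boolean} gives $\I(\M)=\Q[y_j\mid j\in E]/(y_j^2\mid j\in E)$. Condition (b) holds with $I'$ spanned by the monomials not involving $y_i$.

Otherwise, $\delta_*\IC(\M)$ is an orthogonal sum of standard sheaves, by Theorem \ref{thm:existence} and Corollary \ref{cor:decomposition}. Pushing forward does not change the graded space, its pairing, or the operators $y_j$ with $j\ne i$. So $\I(\M)$ is an $\ell'$-stable orthogonal sum of spaces $\I((\M\setminus i)^G)$, with degrees raised by $s=\frac12\crk G$ and pairings multiplied by numbers of sign $(-1)^s$. On such a summand, $\ell'$ acts as $\sum_{j\in G}c_jy_j$. By induction, each summand has the K\"ahler package of degree $\rk G+2s=d$. This is condition (a).
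\end{proof}

\subsection{Proof of Theorem \ref{thm:applications}}
We first show that the vectors $y_F\mathbf1$ with $\rk F=k$ are linearly independent. Suppose that $v=\sum_{\rk F=k}a_Fe_F\mathbf1$ lies in $N_{k-1}(\varnothing)$. Fix $F$ of rank $k$ and $b\in V_F$. Since $N_{d-k}(F)=V(\ge F)$, the vector $b$ belongs to $\Gamma_{d-k}$ of the set of flats of rank at least $k$. Extend it to $w\in N_{d-k}(\varnothing)$ by Lemma \ref{lem:basic}(1). Then $0=\langle v,w\rangle=a_F\langle\mathbf1_F,b\rangle$. We have $\mathbf1_F\ne0$, since otherwise $\mathbf1|_{\ge F}\in C_0(F)=0$. As $b$ was arbitrary, $a_F=0$.

Thus $\H(\M)$ embeds in $\I(\M)$. With $\ell=\sum_iy_i$, Theorem \ref{thm:kahler} shows that $\ell^{j-k}\colon\H^k(\M)\to\H^j(\M)$ is an equivariant injection. Its matrix is supported on pairs of nested flats, so a nonzero term in a nonzero maximal minor gives the matching in (1).

For (2), uniqueness of $\IC(\M)$ gives an action of $\operatorname{Aut}(\M)$ on $\bigoplus_FV_F$ that permutes the stalks and respects the forms and filtrations. Restrict $\Gamma_k$ from the flats of rank at least $p$ to those of rank greater than $p$. By Lemma \ref{lem:basic}, this map is surjective with kernel $\bigoplus_{\rk F=p}(V_F/V_{F,\crk F-1-k})^*$. Summing over $p$, taking the difference of consecutive degrees, and using $\I^k(\M)\cong\I^{d-k}(\M)^*$, we obtain an isomorphism of representations
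\[
\I^k(\M)\cong\bigoplus_F\gr_{k-\rk F}V_F.
\]
Together with \eqref{eq:strict} and hard Lefschetz, this shows that the Poincar\'e polynomials of $\gr V_\varnothing$ and $\I(\M)$ satisfy the conditions that determine $P_\M$ and $Z_\M$, also equivariantly. So $P_\M$ has nonnegative coefficients, and $Z_\M$ is unimodal by hard Lefschetz. Finally, $\gr V_\varnothing=\I(\M)/\mm\I(\M)$ by Lemma \ref{lem:basic}, and $\rho_F$ maps this space onto the corresponding space for $\M_F$. This proves the assertion about $P_\M-P_{\M_F}$. \qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The Chow ring and the augmented Chow ring}\label{sec:rings}
The ring $\CH(\M)$ has generators $y_i$ for $i\in E$ and $x_F$ for proper flats $F$, all of degree one. The relations are
\[
x_Fx_G=0\ \ (F,G\text{ incomparable}),\qquad y_ix_F=0\ \ (i\notin F),\qquad y_i=\sum_{F\not\ni i}x_F.
\]
For $d>0$, the {\bf Chow ring} is $\uCH(\M)=\CH(\M)/(y_i\mid i\in E)$. Let $\beta$ be the image of $-x_\varnothing$ in this ring. Then $\uCH(\M)$ is presented by the $x_F$ with $F$ nonempty, the relations for incomparable flats, and the requirement that $\beta=\sum_{\varnothing\ne F\not\ni i}x_F$ be independent of $i$.

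We quote two facts from \cite[Section 2 and Theorem 1.6(1)]{SS}.
\begin{itemize}
\item The $y_i$ generate a copy of $\H(\M)$ in $\CH(\M)$, with $y_F=\prod_{i\in B}y_i$ for any basis $B$ of $F$.
\item The ring $\CH(\M)$ vanishes above degree $d$, the map $\deg\colon\CH^d(\M)\to\Q$ is an isomorphism with $\deg(y_E)=1$, and the pairing $\deg(\eta\xi)$ is nondegenerate.
\end{itemize}

\subsection{The augmented Chow ring as a sheaf}
Define a ring $A(\M)$ by the same generators and relations as $\CH(\M)$, except that the linear relations become
\[
y_i=1+\sum_{F\not\ni i}x_F.
\]
Let $A_k(\M)$ be the span of the monomials of degree at most $k$. The $y_i$ are now idempotents, so $A(\M)$ is the product, over $S\subseteq E$, of the quotients $R_S$ in which $y_i=1$ for $i\in S$ and $y_i=0$ otherwise. In $R_S$ we have $x_G=0$ unless $G\supseteq S$, and the remaining linear relations are
\[
\sum_{G\supseteq S,\ G\not\ni j}x_G=-1\qquad(j\notin S).
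\]
If $S$ is not a flat, taking $j$ in its closure shows that $R_S=0$. We have $R_E=\Q$. For a proper flat $F$, eliminating $x_F$ gives
\[
R_F=\uCH(\M_F),\qquad\text{with }x_F=-1-\beta.
\]
The projection $e_F$ onto $\prod_{G\ge F}R_G$ is multiplication by $\prod_{i\in B}y_i$, for any basis $B$ of $F$. Comparing presentations gives $e_FA(\M)=A(\M_F)$ and $e_FA_k(\M)=A_k(\M_F)$.

\begin{proposition}\label{prop:chow}
The spaces $R_F$ carry forms for which the filtrations $A_k(\M_F)$ define a sheaf on $\cL(\M)$. Its graded module is $\CH(\M)$, with the pairing $\deg(\eta\xi)$.
\end{proposition}

\begin{proof}
There is a natural surjection $\CH(\M)\to\gr A(\M)$. The module $\mm^p\CH(\M)/\mm^{p+1}\CH(\M)$ is generated by the $y_F$ of rank $p$. Each is killed there by all $y_i$ and by all $x_G$ with $G\not\ge F$, so it generates a quotient of $\uCH(\M_F)$, or of $\Q$ if $F=E$. Hence $\dim\CH(\M)\le\sum_F\dim R_F$, and the surjection is an isomorphism.

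Let $\int\colon A(\M)\to\Q$ be the functional that kills $A_{d-1}(\M)$ and induces $\deg$, and put $\langle a,b\rangle=\int ab$. Poincar\'e duality for $\CH(\M)$ shows that this form is nondegenerate, with $A_k(\M)^\perp=A_{d-1-k}(\M)$. The factors $R_F$ are mutually orthogonal. The restriction of $\int$ to $e_FA(\M)$ kills $A_{\crk F-1}(\M_F)$ and takes the value $1$ on the unit of $R_E$, so it is the corresponding functional for $\M_F$. This proves (S1) at every flat.

It suffices to prove (S2) at $\varnothing$, for all matroids of positive rank. The restriction of $A_k(\M)$ is contained in $L_k(\varnothing)$. By \eqref{eq:perp}, equality for all $k$ amounts to the following claim: each $a\in A_j(\M)$ with $a_\varnothing=0$ lies in $C_j(\varnothing)$. The projection to $R_\varnothing$ sends $A_j(\M)$ onto $\uCH^{\le j}(\M)$ and induces the quotient map $\CH(\M)\to\uCH(\M)$. So the leading term of $a$ lies in the ideal of the $y_i$. By induction on $j$, we get $a\in\sum_iy_iA_{j-1}(\M)$. This sum is orthogonal to $L_{d-1-j}(\varnothing)$ by (S1) at the flats of rank one, which proves the claim.
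\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We construct linear maps $f_F\colon V_F\to R_F$ on the stalks of $\IC(\M)$ whose direct sum $f$ sends each $N_k(F)$ into $A_k(\M_F)$. Let $f_E$ be the identity, and suppose that $f$ is defined strictly above $F$. Choose a basis of $V_F$ adapted to its filtration. For a basis vector $a$ first appearing in $V_{F,j}$, choose $(a,v)\in N_j(F)$. By (S2) for $A(\M)$, there is $a'\in R_F$ with $(a',f(v))\in A_j(\M_F)$. Put $f_F(a)=a'$. The space $N_k(F)$ is spanned by $C_k(F)$ and the chosen vectors $(a,v)$ with $j\le k$. Parts (2) and (3) of Lemma \ref{lem:basic}, applied to both sheaves, show that $f$ sends $C_k(F)$ into $A_k(\M_F)$. This completes the construction. Passing to graded modules gives an $\H(\M)$-linear map $\I(\M)\to\CH(\M)$ with $\mathbf1\mapsto1$.

Any graded $\H(\M)$-linear map $g\colon\I(\M)\to\CH(\M)$ with $g(\mathbf1)=1$ preserves pairings. Indeed, $\deg(g(\eta)g(\xi))=\langle\theta\eta,\xi\rangle$ for a graded module endomorphism $\theta$. It is a scalar by Lemma \ref{lem:rigid}, and evaluating at $\eta=\mathbf1$ and $\xi=y_E\mathbf1$ gives $\theta=1$.

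Consequently, $\I(\M)$ embeds in $\CH(\M)$ as a nondegenerate submodule, hence as a direct summand. It is indecomposable by Lemma \ref{lem:rigid}. Any decomposition of $\CH(\M)$ has just one summand that is nonzero in degree zero, so the Krull--Schmidt theorem gives an isomorphism $\I(\M)\cong\IH(\M)$. After scaling, it sends $\mathbf1$ to $1$ and therefore preserves pairings. Theorem \ref{thm:main} now follows from Theorem \ref{thm:kahler}. \qed

\section{The canonical decomposition}\label{sec:canonical}

We now deduce the fifteen-part theorem of \cite[Section 3.4]{SHT}. Nothing above depends on this section.

\subsection{The statements}
We need some further facts from \cite[Section 2 and Theorem 1.6]{SS}. The ring $\uCH(\M)$ satisfies Poincar\'e duality for a degree map $\udeg$ in degree $d-1$. We extend degree maps by zero to other degrees. For each proper flat $F$, there are a surjective graded ring homomorphism and an injective linear map
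\[
\varphi^F\colon\CH(\M)\to\uCH(\M_F)\otimes\CH(\M^F),\qquad\psi^F\colon\uCH(\M_F)\otimes\CH(\M^F)\to\CH(\M),
\]
with $\psi^F\varphi^F(\eta)=x_F\eta$ and $\deg\circ\,\psi^F=\udeg\otimes\deg$. In particular, $\psi^F$ is adjoint to $\varphi^F$. The map $\varphi^F$ sends $x_G$ to $1\otimes x_G$ if $G<F$, to $x_{G\setminus F}\otimes1$ if $G>F$, and to zero if $G$ is incomparable to $F$. It sends $y_i$ to $1\otimes y_i$ if $i\in F$ and to zero otherwise, and it sends $x_F$ to $-\beta\otimes1-1\otimes\alpha$ for a class $\alpha$ of degree one. For nonempty $F$, there are maps $\underline\varphi^F,\underline\psi^F$ with the same properties, with $\uCH$ in place of $\CH$, and $\underline\varphi^F(\beta)=1\otimes\beta$.

Following \cite[Section 3]{SHT}, define recursively
\begin{gather*}
\K_F(\M)=\psi^F\big(\uJ(\M_F)\otimes\CH(\M^F)\big),\qquad\uK_F(\M)=\underline\psi^F\big(\uJ(\M_F)\otimes\uCH(\M^F)\big),\\
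\uIH(\M)=\Big(\sum_{\varnothing<F<E}\uK_F(\M)\Big)^\perp,\qquad
\uJ^k(\M)=\begin{cases}\uIH^k(\M)&\text{if }2k\le d-2,\\ \beta^{2k-d+2}\,\uIH^{d-2-k}(\M)&\text{if }2k\ge d-2,\end{cases}\\
\IH_\circ(\M)=\Big(\sum_{\varnothing<F<E}\K_F(\M)\Big)^\perp,\qquad\IH(\M)=\Big(\sum_{F<E}\K_F(\M)\Big)^\perp.
\end{gather*}
In this section, $\IH(\M)$ means this particular submodule. The spaces $\uK_F(\M)$ and $\uIH(\M)$ are stable under $\beta$. The space $\IH_\circ(\M)$ is stable under $x_\varnothing$ and the $y_i$.

\begin{theorem}\label{thm:all}
Let $d>0$, and let $\ell$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item The module $\IH(\M)$ is indecomposable and contains $1$, and
\begin{gather*}
\CH(\M)=\IH(\M)\oplus\bigoplus_{F<E}\K_F(\M)=\IH_\circ(\M)\oplus\bigoplus_{\varnothing<F<E}\K_F(\M),\\
\uCH(\M)=\uIH(\M)\oplus\bigoplus_{\varnothing<F<E}\uK_F(\M).
\end{gather*}
\item The pair $(\uIH(\M),\beta)$ has the K\"ahler package of degree $d-1$. For all small $\epsilon>0$, the pairs $(\IH(\M),\ell)$ and $(\IH_\circ(\M),\ell-\epsilon x_\varnothing)$ have the K\"ahler package of degree $d$.
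\item The socles of $\IH(\M)$ over $\H(\M)$ and of $\IH_\circ(\M)$ over $\H(\M)[x_\varnothing]$ vanish in degrees $\le d/2$. The kernel of $\beta$ on $\uIH(\M)$ vanishes in degrees $\le(d-2)/2$.
\end{enumerate}
\end{theorem}

\subsection{The submodules indexed by flats}
The space $\K_F(\M)$ is spanned by products $x_Fau$ of the following kind. The factor $a$ is a homogeneous polynomial in the $x_G$ with $G>F$ that represents an element of $\uJ(\M_F)$. The factor $u$ is a monomial in the $x_G$ with $G<F$ and the $y_i$ with $i\in F$. The next lemma and its short proof follow \cite[Sections 3.3 and 7.1]{SHT}.

\begin{lemma}\label{lem:K}
The spaces $\K_F(\M)$ are mutually orthogonal. If $(\uIH(\M_F),\beta)$ has the K\"ahler package of degree $\crk F-1$, then $\K_F(\M)$ is nondegenerate. The same holds for the spaces $\uK_F(\M)$.
\end{lemma}

\begin{proof}
For incomparable flats, use $x_Fx_G=0$. For $F<G$, applying $\varphi^F$ to the spanning products shows that $\varphi^F\K_G(\M)\subseteq\uK_{G\setminus F}(\M_F)\otimes\CH(\M^F)$. This is orthogonal to $\uJ(\M_F)\otimes\CH(\M^F)$, because $\uJ(\M_F)\subseteq\uIH(\M_F)$. Adjointness gives the first assertion.

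The pairing of $\psi^F\mu$ with $\psi^F\nu$ is $-(\udeg\otimes\deg)\big((\beta\otimes1+1\otimes\alpha)\mu\nu\big)$. The term with $\beta$ is nonzero only when the degrees in the first tensor factor add up to $\crk F-2$, and the term with $\alpha$ only when they add up to $\crk F-1$. So the pairing is block triangular, and it is nondegenerate if the term with $\beta$ is. That term is, up to sign, the tensor product of the pairing on $\CH(\M^F)$ with the form $\udeg(\beta ab)$ on $\uJ(\M_F)$. The latter is nondegenerate by Poincar\'e duality and hard Lefschetz for $\uIH(\M_F)$. The underlined case is identical.
\end{proof}

Let $\widetilde\K_F\subseteq A(\M)$ be the span of the same products $x_Fau$, now evaluated in $A(\M)$. It is stable under the $y_i$, so it is the sum of its components in the factors $R_G$. Substituting the values of the generators in $R_G$ gives
\begin{equation}\label{eq:components}
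\widetilde\K_F=(1+\beta)\uJ(\M_F)\oplus\bigoplus_{G<F}\uK_{F\setminus G}(\M_G)\ \subseteq\ R_F\oplus\bigoplus_{G<F}R_G.
\end{equation}

\begin{lemma}\label{lem:lift}
Let $\Phi$ be a set of proper flats $F$ for which $\K_F(\M)$ is nondegenerate. Then $(\sum_{F\in\Phi}\widetilde\K_F)^\perp$ is an orthogonal summand of the sheaf $A(\M)$, with graded module $(\sum_{F\in\Phi}\K_F(\M))^\perp$.
\end{lemma}

\begin{proof}
The product $x_Fau\in A(\M)$ depends only on the classes of $a$ in $\uCH(\M_F)$ and of $u$ in $A(\M^F)$. Indeed, the quadratic relations of these rings hold in $A(\M)$. Their linear relations hold after multiplication by $x_F$: use $x_F(y_j-y_{j'})=0$ for $j,j'\notin F$, and the linear relation for $y_j$ when $j\in F$. Hence $\dim\widetilde\K_F\le\dim\uJ(\M_F)\cdot\dim A(\M^F)=\dim\K_F(\M)$.

Let $\widetilde\K$ and $\K$ be the two sums over $\Phi$. By Lemma \ref{lem:K}, the sum $\K$ is direct and nondegenerate. Since $\gr\widetilde\K\supseteq\K$, the dimension bound gives equality. Then $\gr(\widetilde\K^\perp)\subseteq\K^\perp$, again with equality by dimension. As $\CH(\M)=\K\oplus\K^\perp$, each $A_k(\M)$ is the direct sum of its intersections with $\widetilde\K$ and $\widetilde\K^\perp$. Both spaces are stable under the $y_i$, so every stalk and every $A_k(\M_G)=e_GA_k(\M)$ splits accordingly. The two summands inherit (S1) and (S2).
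\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}
Write $\cS(\M)=(\sum_{F<E}\widetilde\K_F)^\perp$ and $\cS_\circ(\M)=(\sum_{\varnothing<F<E}\widetilde\K_F)^\perp$. We use induction on $d$, proving also that $\cS(\M)\cong\IC(\M)$. This extra assertion is clear for $d=0$.

\medskip\noindent\emph{The module $\uIH(\M)$.}
Lemma \ref{lem:K} and induction give the decompositions involving $\IH_\circ(\M)$ and $\uIH(\M)$, and show that these two spaces are nondegenerate. By Lemma \ref{lem:lift}, $\cS_\circ(\M)$ is a sheaf. By \eqref{eq:components}, its part on the flats $\ge G$ is $\cS(\M_G)$ for each $G\ne\varnothing$. It is thus minimal on the nonempty flats, where it must agree with $\IC(\M)$. By Theorem \ref{thm:existence} and Lemma \ref{lem:boundary}(1), it has definite boundary at $\varnothing$.

The element $x_\varnothing\in A(\M)$ is supported in $R_\varnothing$, where it equals $-1-\beta$. Since $\deg\circ\,\psi^\varnothing=\udeg$, we have $\int x_\varnothing a=\udeg(a)$ for $a\in R_\varnothing$. So the form on $R_\varnothing=\uCH(\M)$ is
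\[
\langle a,b\rangle=-\udeg\big((1+\beta)^{-1}ab\big).
\]
By \eqref{eq:components}, the stalk of $\cS_\circ(\M)$ at $\varnothing$ is therefore $\uIH(\M)$, filtered by degree.

Let $2k<d$, and let $a\in\uIH^k(\M)$ be nonzero with $\beta^{d-2k}a=0$. Working in $\cS_\circ(\M)$, lift it to $(a,v)\in N_k(\varnothing)$. This space is isotropic, so
\[
\langle v,w\rangle=\udeg\big((1+\beta)^{-1}ab\big)\quad\text{for all }(b,w)\in N_k(\varnothing).
\]
The right side vanishes for $b\in\uIH^{\le k-1}(\M)$, so $v\perp L_{k-1}(\varnothing)$. If $v$ were in $C_k(\varnothing)$, Lemma \ref{lem:basic}(3) would make $a$ orthogonal to $\uIH^{d-1-k}(\M)$, contrary to nondegeneracy. Definiteness of the boundary now gives
\[
0<(-1)^{d+k-1}\langle v,v\rangle=(-1)^k\udeg(\beta^{d-1-2k}a^2).
\]
This proves (2) for $\uIH(\M)$, and (3) follows from hard Lefschetz.

\medskip\noindent\emph{The module $\IH(\M)$.}
Lemmas \ref{lem:K} and \ref{lem:lift} now apply also to $F=\varnothing$. They give the remaining decomposition, and show that $\cS(\M)$ is a sheaf with graded module $\IH(\M)$. It agrees with $\cS_\circ(\M)$ on the nonempty flats. By \eqref{eq:components} and hard Lefschetz for $\beta$, its stalk at $\varnothing$ is
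\begin{equation}\label{eq:stalk}
\{a\in\uIH(\M)\mid\udeg(a\,\uJ(\M))=0\}=\bigoplus_{2k<d}\{a\in\uIH^k(\M)\mid\beta^{d-2k}a=0\}.
\end{equation}
By \eqref{eq:strict} and Lemma \ref{lem:boundary}(1), the sheaf $\cS(\M)$ is minimal. So $\cS(\M)\cong\IC(\M)$ and $\IH(\M)\cong\I(\M)$, compatibly with pairings. The remaining assertions about $\IH(\M)$ follow from Lemma \ref{lem:rigid} and Theorem \ref{thm:kahler}.

\medskip\noindent\emph{The module $\IH_\circ(\M)$.}
Write $x,\varphi,\psi$ for $x_\varnothing,\varphi^\varnothing,\psi^\varnothing$, so that $\ell x=0$ and $\varphi\psi(a)=-\beta a$. Let $r=d-2k\ge0$. We have
\[
\IH^k_\circ(\M)=\IH^k(\M)\oplus\psi\big(\uIH^{k-1}(\M)\big).
\]
By (3) for $\IH(\M)$, an element killed by all $y_i$ has the form $\psi(a)$. If it is also killed by $x$, then $\beta a=0$, so $a=0$. This proves (3).

Suppose that $\eta\in\IH_\circ^k(\M)$ is killed by $(\ell-\epsilon x)^{r+1}$. Write $\eta=p+\ell q+\psi(a)$ with $p,q\in\IH(\M)$ and $\ell^{r+1}p=0$. By \eqref{eq:stalk}, we have $\beta^r\varphi(p)=0$. The condition on $\eta$ thus becomes
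\[
\ell^{r+2}q=-\epsilon^{r+1}\psi(\beta^{r+1}a).
\]
Applying $\varphi$ gives $\beta^{r+2}a=0$. Since $\ell^{r+2}$ is injective on $\IH^{k-1}(\M)$, we also get $q=\epsilon^{r+1}\lambda(a)$ for a linear map $\lambda$ independent of $\epsilon$. Then $\deg((\ell-\epsilon x)^r\eta^2)$ equals
\[
\Big[\deg(\ell^rp^2)-\epsilon^r\udeg\big(\beta^{r-1}\varphi(p)^2\big)\Big]
+\epsilon^r\Big[-\udeg(\beta^{r+1}a^2)+\epsilon^{r+2}\deg\big(\ell^{r+2}\lambda(a)^2\big)\Big],
\]
where the term involving $\varphi(p)$ is omitted if $r=0$. By the Hodge--Riemann relations for $\IH(\M)$ and $\uIH(\M)$, the leading terms of the two brackets are definite of sign $(-1)^k$, on $\ker\ell^{r+1}$ and $\ker\beta^{r+2}$ respectively. The brackets remain definite for small $\epsilon>0$, which proves (2). \qed

\end{document}
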